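\documentclass{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{condition}[lemma]{Condition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\G}{\mathsf G}
\newcommand{\N}{\mathsf N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ff}{\mathrm f}
\setlist{noitemsep,topsep=4pt}

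\begin{document}
\title{A Superdiffusive Invariance Principle for Critical Gaussian Flows\\ and Applications to Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study a particle carried by an incompressible Gaussian velocity field with completely monotone time correlations. There is no small parameter, and the field lies at the threshold where the effective diffusivity diverges. We prove that the rescaled trajectory converges to a Wiener process, and that the normalization, constant included, is given by the self-consistent equation of Corrsin and Saffman. For the curl of the two-dimensional stochastic heat equation this gives $\E|X_t|^2\sim 2\pi^{-1/2}\,t\sqrt{\log t}$, with or without molecular diffusion. For critical Volterra fields with correlation decay $t^{-\beta}$ and positive molecular diffusivity, the correction is $(\log t)^{1/(2-\beta)}$. In both cases we deduce that the $N$-point motion converges to independent Wiener processes and that the transport equation homogenizes to the heat equation.
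\end{abstract}

{\noindent\scriptsize\textit{MSC2020 Subject classification:} 60F17, 60K37, 34F05, 76F25}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article determines the long-time behaviour of a particle in a random vector field whose correlations decay just too slowly for ordinary diffusion. Let $d\geq2$ and $\kappa\geq0$. The position of the particle solves
\begin{equation}\label{eq:sde}
dX_t=V(t,X_t)\,dt+\sqrt{2\kappa}\,dB_t,\qquad X_0=0.
\end{equation}
Here $B$ is a Wiener process in $\R^d$ and $V$ is an independent, centered, divergence-free Gaussian field with
\begin{equation}\label{eq:cov}
\E[V(t+s,x+z)\otimes V(s,z)]=\frac d{d-1}\int e^{-\gamma|t|+ik\cdot x}\,\Pi(k)\,\mu(d\gamma,dk),
\qquad \Pi(k)=\id-\frac{k\otimes k}{|k|^2}.
\end{equation}
If $\gamma$ is a function of $k$, this is the usual Markovian model of turbulent transport. Averaging over $\gamma$ produces non-Markovian fields with power law memory.

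Our starting point is the work of Gehringer, Li, and Sieber \cite{GLS} on the equation $\dot x_t=\eps^{-1/2}f(x_t,y_{t/\eps})$, where $y$ is a Gaussian Volterra process. They show that the $N$-point motion converges to that of a Kunita flow, whose covariance is the time integral of the correlation of $f$. Two features of their setting are essential. The particle barely moves during one correlation time, and a condition on the Hermite rank makes the time integral converge. For Gaussian incompressible fields, we give up both features. The decay of the correlation seen by the particle then depends on how far the particle travels, which is the quantity we want to find.

There is a classical heuristic for closing this loop, due to Corrsin \cite{Cor} and Saffman \cite{Saf}. Pretend that $X_t$ is independent of $V$ and Gaussian with covariance $2\sigma(t)\,\id$. Equating $\sigma''(t)\,\id$ with $\E[V(t,X_t)\otimes V(0,0)]$ gives
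\begin{equation}\label{eq:corrsin}
\sigma''(t)=\int e^{-\gamma t-|k|^2\sigma(t)}\,\mu(d\gamma,dk),\qquad\sigma(0)=0,\quad\sigma'(0)=\kappa .
\end{equation}
Neither assumption is true. We prove that at criticality the conclusion is nevertheless asymptotically exact, however strong the field.

Let us describe what is known. If $\int(\gamma+\kappa|k|^2)^{-1}d\mu<\infty$, the mean square displacement grows at most linearly. Central limit theorems in this regime are found in \cite{FK,KO,KLO,Cho}. The best known critical case is the two-dimensional fluid, for which a scaling argument going back to \cite{WAG} predicts $\E|X_t|^2\approx t\sqrt{\log t}$. For \emph{static} critical fields with $\kappa>0$, the first bounds are due to T\'oth and Valk\'o \cite{TV}. The exponent of the logarithm was obtained by Cannizzaro, Haunschmid-Sibitz, and Toninelli \cite{CHT}, and the exact order by Chatzigeorgiou, Morfe, Otto, and Wang \cite{CMOW}. Armstrong, Bou-Rabee, and Kuusi \cite{ABK} proved a quenched invariance principle with the exact constant. A superdiffusive limit theorem is also known for the two-dimensional stochastic Burgers equation \cite{CMT}.

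For particles in \emph{time-dependent} critical fields, the closest earlier work is that of de Lima Feltes and Weber \cite{FW}. They consider the curl of stochastic heat equations, with $\kappa>0$, and estimate the Laplace transform of $\E|X_t|^2$. In the $\sqrt{\log}$ regime their bounds match up to powers of $\log\log$. To our knowledge, neither the exact asymptotics nor a limit law was known for this model.

\medskip
\noindent{\bf Main Results.} Under the criticality assumption of Condition \ref{cond}, {\bf Theorem \ref{thm:A}} states that
\[
\E|X_t|^2\sim2d\,\sigma(t),\qquad \frac{X_{\cdot/\eps}}{\sqrt{2\sigma(1/\eps)}}\Rightarrow W,
\]
where $W$ is a standard Wiener process. Corollary \ref{cor} makes $\sigma$ explicit in three examples. {\bf Theorem \ref{thm:B}} gives the limit of the $N$-point motion and the homogenization of the transport equation. Our hypotheses exclude static and nearly static fields, such as those with $\gamma=|k|^{2s}$, $s>1$. When $\kappa=0$ they require $|k|^2\lesssim\gamma$.

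Theorem \ref{thm:A} is proved in Section \ref{sec:limit} by constructing approximate eigenfunctions of the generator close to the plane waves. On large scales we iterate a two-scale expansion, one frequency shell at a time. This idea comes from \cite{CMOW}. The error of the iteration is small only if it starts from an accurate corrector at a scale where the effective diffusivity is already large. Since neighbouring shells are not separated, such a starting point is the main difficulty. In \cite{ABK} the analogous difficulty is met with high-contrast homogenization theory. We instead take a single corrector, condition it on the modes faster than a given rate, and apply the pigeonhole principle to the energy of the resulting martingale. Pigeonholing over scales is familiar in homogenization, but we have not seen it used in this way. Theorem \ref{thm:B} is proved in Section \ref{sec:hom}.

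\section{Preliminaries}

This section fixes the model and collects the basic estimates. Unless stated otherwise, constants in $\lesssim$ and $\asymp$ depend only on $d$, $\kappa$, and $\mu$.

\subsection{The Velocity Field}

Let $\mu$ be a finite measure with bounded support on $(0,\infty)\times(\R^d\setminus\{0\})$, invariant under orthogonal transformations of $k$. We call its points $(\gamma,k)$ \emph{modes}. All sets of modes below are invariant under these transformations. The field $V$ has a continuous version which is smooth in $x$ and grows sublinearly. Hence \eqref{eq:sde} generates a flow $\varphi_t$ of volume-preserving diffeomorphisms.

\begin{condition}\label{cond}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For some $\beta\in(0,1)$, we have $\mu(\gamma\leq\lambda,\ |k|^2\leq\rho)\lesssim\lambda^\beta\rho^{1-\beta}$ whenever $0<\lambda\leq\rho$.
\item $\int(\gamma+|k|^2)^{-1}d\mu=\infty$.
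\item Either $\kappa>0$, or $|k|^2\lesssim\gamma$ holds $\mu$-almost everywhere.
\end{enumerate}
\end{condition}

This condition is in force throughout. By (i), we have $\mu(\gamma+|k|^2\leq\lambda)\lesssim\lambda$, and a dyadic decomposition gives
\begin{equation}\label{eq:dyadic}
\int_{\{\gamma\leq\lambda,\ \gamma+|k|^2>\rho\}}\frac{d\mu}{\gamma+|k|^2}\lesssim
\begin{cases}(\lambda/\rho)^\beta,&\rho\geq\lambda,\\ 1+\log(\lambda/\rho),&\rho\leq\lambda.\end{cases}
\end{equation}

\begin{example}\label{ex}
Let $\mathfrak m$ be a finite, rotation invariant measure with bounded support on $\R^d\setminus\{0\}$, and let $\alpha>0$. The following fields satisfy Condition \ref{cond}. Asymptotics refer to $\rho\to0$.
\begin{enumerate}
\item \emph{Heat equation.} Let $\gamma=|k|^2$, let $k$ be distributed according to $\mathfrak m$ with $\mathfrak m(|k|^2\leq\rho)\sim\alpha\rho$, and let $\kappa\geq0$. The curl of the mollified two-dimensional stochastic heat equation, normalized as in \cite{FW}, has $\alpha=1/(8\pi)$.
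\item \emph{Volterra fields.} Let $\beta\in(0,1)$, $\kappa>0$, and $\mu=\Gamma(\beta)^{-1}\gamma^{\beta-1}\mathbf 1_{\gamma\leq1}\,d\gamma\otimes\mathfrak m$, with $\mathfrak m(|k|^2\leq\rho)\sim\alpha\rho^{1-\beta}$. The covariance is a spatial covariance times a function $r(t)\sim t^{-\beta}$. In time, $V$ is a non-Markovian moving average.
\item \emph{Fast decorrelation.} Let $\gamma=|k|^{2s}$ with $s\in(0,1)$, let $k$ be distributed according to $\mathfrak m$ with $\mathfrak m(|k|^2\leq\rho)\sim\alpha\rho^s$, and let $\kappa\geq0$.
\end{enumerate}
\end{example}

\subsection{Wiener Chaos}

We refer to \cite{Jan} for background. Let $\mathcal H$ be the real Hilbert space of $\mathbb C^d$-valued functions of the modes with $k\cdot h=0$ and $h(\gamma,-k)=\overline{h(\gamma,k)}$, normed by $|h|^2_{\mathcal H}=\frac d{d-1}\int|h|^2d\mu$. Let $y$ be the reversible Ornstein--Uhlenbeck process with
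\[
\E[y_t(h)y_s(h')]=\langle e^{-\gamma|t-s|}h,h'\rangle_{\mathcal H},
\]
and set $(\tau_xy_t)(h)=y_t(e^{ik\cdot x}h)$. We realize the field as $e\cdot V(t,x)=(\tau_xy_t)(\Pi e)$ for $e\in\R^d$. For a set of modes $A$, the field $V_A$ is defined in the same way with $\mathbf 1_A\Pi e$.

An \emph{observable} with wave vector $p\in\R^d$ is a field $u(t,x)=e^{ip\cdot x}\tilde u(\tau_xy_t)$, where $\tilde u$ has a finite chaos expansion. It is \emph{stationary} if $p=0$. We write $\|u\|$ and $\langle u,v\rangle$ for the norm and the inner product of $\tilde u,\tilde v$ in $L^2$. The component of $u$ in the $n$th chaos has a kernel depending on $n$ modes $(\gamma_i,k_i)$. Set
\[
g=\gamma_1+\dots+\gamma_n,\qquad q=p+k_1+\dots+k_n .
\]
The gradient $\nabla$ multiplies the kernel by $iq$. Let $\G$ and $\N$ multiply it by $g$ and $n$, respectively, so that $-\G$ is the generator of $y$. Let $\nu_u(dg,dq)$ be the joint spectral measure of $u$ for $(\G,-i\nabla)$, and define
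\[
\|u\|_{\pm1}^2=\int(g+\kappa|q|^2)^{\pm1}\,d\nu_u .
\]
If $\DD$ denotes $\sqrt\gamma$ times the Malliavin derivative, then $\|u\|_1^2=\|\DD u\|^2+\kappa\|\nabla u\|^2$. By Condition \ref{cond}(iii), $\|V_A\|_{-1}^2\asymp\int_A(\gamma+|k|^2)^{-1}d\mu$. We use the following standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item If $u$ and $v$ depend on disjoint sets of modes, they are independent, $\G(uv)=u\G v+v\G u$, and $\nu_{uv}=\nu_u*\nu_v$. Likewise, let $u$ not depend on the modes in $A$, and let $Y$ be obtained by multiplying the kernel of $V_A$ by a bounded real function $b(\gamma,|k|)$. Then $\nu_{Y\cdot\nabla u}$ is the image of
\[
\tfrac d{d-1}|\Pi(k)q|^2\,b^2\,\mathbf 1_A\,\mu(d\gamma,dk)\,\nu_u(dg,dq)
\]
under $(\gamma+g,k+q)$. The average of $\frac d{d-1}|\Pi(k)q|^2$ over the direction of $k$ is $|q|^2$.
\item If $Y$ is in the first chaos of the modes in $A$, and $u$ has degree at most $Q$ in these modes, then $\|Yu\|\leq2\sqrt{Q+1}\,\|Y\|\|u\|$.
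\item (Hypercontractivity) $\|u\|_{L^6}\leq\|5^{\N/2}u\|$.
\end{enumerate}

\subsection{Forward and Backward Martingales}

Set $\cL=-\G+\kappa\Delta+V\cdot\nabla$. Since $V$ is divergence-free, $V\cdot\nabla$ is antisymmetric. Thus $\cL^*$ is obtained by changing the sign of $V$, and $-\mathrm{Re}\langle\cL u,u\rangle=\|u\|_1^2$. The next result is classical, see \cite{PS,LZ,KLO}. We recall the proof because we need it for $p\neq0$.

\begin{proposition}\label{prop:ito}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For each $T$, the pair of processes $(\tau_{X_T}y,B)$ has the law of $(y,B)$.
\item Let $u$ be an observable, or the sum of a linear function and a stationary observable. Then $M_t=u(t,X_t)-u(0,0)-\int_0^t\cL u(s,X_s)\,ds$ is a continuous martingale, and
\[
\langle M,\bar M\rangle_t=2\int_0^t\big(|\DD u|_{\mathcal H}^2+\kappa|\nabla u|^2\big)(s,X_s)\,ds .
\]
\item For every observable $f$, we have $\big\|\sup_{t\leq T}|\int_0^tf(s,X_s)\,ds|\big\|_{L^2}\lesssim\sqrt T\,\|f\|_{-1}$. If $f=V_A$, the same bound holds in $L^6$.
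\end{enumerate}
\end{proposition}

\begin{proof}
For $F\geq0$ and a probability density $\psi$, stationarity and volume preservation give
\begin{align*}
\E F(\tau_{X_T}y,B)&=\E\int\psi(x)F(\tau_{\varphi_T(x)}y,B)\,dx=\E\int\psi(\varphi_T^{-1}(z))F(\tau_zy,B)\,dz\\
&=\E\int\psi(z+\varphi_T^{-1}(0))F(y,B)\,dz=\E F(y,B).
\end{align*}
This is (a). For polynomials in finitely many $y_t(h)$, part (b) is the It\^o--Wentzell formula. It extends by density and (a), since $\cL$, $\DD$, and $\nabla$ are bounded on observables of bounded degree.

The path $X_{T-t}-X_T$ solves \eqref{eq:sde} with the velocity $-V(T-t,X_T+\cdot)$. By (a) and the reversibility of $y$, part (b) applies to it with $\cL^*$ and gives a martingale $M^*$. Adding the two identities, we obtain
\[
2\int_0^t(\G-\kappa\Delta)u(s,X_s)\,ds=M_t+e^{ip\cdot X_T}(M_T^*-M_{T-t}^*).
\]
Take $u=(\delta+\G-\kappa\Delta)^{-1}f$, apply Doob's inequality, and let $\delta\to0$. For $f=V_A$, the derivative $\DD u$ is deterministic and $\nabla u$ is Gaussian. The Burkholder--Davis--Gundy inequality then gives the bound in $L^6$.
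\end{proof}

\subsection{Estimates on the Advection Term}

Part (b) below says that slow modes act weakly on functions of fast modes. Part (c) is a graded sector condition in the sense of \cite{SVY,KO}.

\begin{lemma}\label{lem:adv}
Let $Y=V_A$.
\begin{enumerate}[label=(\alph*)]
\item If $u$ does not depend on the modes in $A$, then $\|Y\cdot\nabla u\|_{-1}\lesssim\|Y\|_{-1}\|\nabla u\|$.
\item Let $u$ be stationary and depend only on modes with $\gamma>\rho$. Then $\|\nabla u\|_{-1}\lesssim\rho^{-1/2}\|u\|_1$. If $A\subset\{\gamma\leq\lambda\}$ with $\lambda\leq\rho$, then $\|Y\cdot\nabla u\|_{-1}\lesssim(\lambda/\rho)^{\beta/2}\|u\|_1$.
\item Write $Y\cdot\nabla=\mathsf A_++\mathsf A_-$, where $\mathsf A_\pm$ changes the degree by $\pm1$. For stationary $u$,
\[
\|\mathsf A_\pm u\|_{-1}\lesssim\|Y\|_{-1}\|(\N+1)^{1/2}u\|_1 .
\]
\item If $A$ is bounded away from $(0,0)$, and $u,v$ are stationary of degree at most $Q\geq1$, then
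\[
|\E[Yuv]|\lesssim\sqrt Q\,\|Y\|_{-1}\big(\|u\|_1\|v\|+\|u\|\|v\|_1\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b), we use (F1) and $\Pi(k)q=\Pi(k)(k+q)$ to get
\[
\|Y\cdot\nabla u\|_{-1}^2\lesssim\int\!\!\int_AI\,d\mu\,d\nu_u,\qquad I=\frac{|q|^2\wedge|k+q|^2}{\gamma+g+\kappa|k+q|^2}.
\]
Always $I\leq|q|^2/\gamma$. If $\kappa>0$, then $I\leq1/\kappa$, and $I\lesssim|q|^2/|k|^2$ when $|k|>2|q|$. In all cases $I\lesssim|q|^2/(\gamma+|k|^2)$, which proves (a).

In (b) we may take $u$ centered. On the support of $\nu_u$ we then have $g\geq\rho$ and
\[
|q|\lesssim\rho^{-1/2}(g+\kappa|q|^2).
\]
For $\kappa>0$ this follows from $2\sqrt\rho\,|q|\leq g+|q|^2$. For $\kappa=0$ it follows from $|k_i|\lesssim\gamma_i^{1/2}\leq\rho^{-1/2}\gamma_i$. This gives the first bound. If $\kappa=0$, it also gives the second, because $I\leq|q|^2/g$ and $\mu(A)\lesssim\lambda$. If $\kappa>0$, put $s=g+|q|^2\geq\rho$ and split the inner integral at $|k|^2=4s$. By Condition \ref{cond}(i) and \eqref{eq:dyadic}, both parts are $\lesssim s(\lambda/s)^\beta\leq s(\lambda/\rho)^\beta$.

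For (c), it suffices to bound $\mathsf A_+$ on the $n$th chaos, since $\mathsf A_-=-\mathsf A_+^*$. The kernel of $\mathsf A_+u$ is the symmetrization of that of $Y'\cdot\nabla u$, where $Y'$ is an independent copy of $Y$. The proof of (a) therefore gives $\|\mathsf A_+u\|_{-1}\lesssim\sqrt{n+1}\,\|Y\|_{-1}\|\nabla u\|$, which settles the case $\kappa>0$. If $\kappa=0$, the duality between the Wick product and the Malliavin derivative gives
\[
|\langle\mathsf A_+u,v\rangle|\lesssim\|Y\|_{-1}\|\nabla u\|\|\DD v\| .
\]
Here $\|\nabla u\|\lesssim\sqrt n\,\|u\|_1$, because $|q|^2\leq n\sum|k_i|^2\lesssim ng$.

For (d), fix a component of $Y$ and put $\psi=(\G-\kappa\Delta)^{-1}Y$. Then
\[
\E[Yuv]=\E\langle\DD(uv),\DD\psi\rangle_{\mathcal H}+\kappa\,\E[\nabla(uv)\cdot\nabla\psi].
\]
Now use the product rule. The derivative $\DD\psi$ is deterministic, (F2) applies to $\nabla\psi$, and $\|\psi\|_1=\|Y\|_{-1}$.
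\end{proof}

\section{The Superdiffusive Limit Theorem}\label{sec:limit}

\subsection{Statement of the Result}

Equation \eqref{eq:corrsin} has a unique solution on $[0,\infty)$, which is increasing and convex. Set $R_\eps=\sqrt{2\sigma(1/\eps)}$. Expectations and weak limits refer to the joint law of $V$ and $B$.

\begin{theorem}\label{thm:A}
Assume Condition \ref{cond}. Then $\sigma(t)/t\to\infty$, and the following hold.
\begin{itemize}
\item \textbf{\textup{(Mean square displacement)}} $\E|X_t|^2\sim2d\,\sigma(t)$ as $t\to\infty$.
\item \textbf{\textup{(Invariance principle)}} For every $T>0$, the processes $X^\eps_t=R_\eps^{-1}X_{t/\eps}$ converge weakly in $\mathcal C([0,T],\R^d)$, as $\eps\to0$, to a standard Wiener process.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
In the three cases of Example \ref{ex}, $\E|X_t|^2/(2dt)$ is asymptotic to
\[
\sqrt{2\alpha\log t},\qquad\big(\alpha\,\Gamma(3-\beta)\log t\big)^{\frac1{2-\beta}},\qquad\alpha\log t,
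\]
respectively. The invariance principle holds with the corresponding normalization.
\end{corollary}

\begin{remark}
These constants depend neither on $\kappa$ nor on the high-frequency part of the field. For the model of \cite{FW} with the standard heat equation, we obtain $\E|X_t|^2\sim2\pi^{-1/2}t\sqrt{\log t}$.
\end{remark}

\subsection{The Effective Diffusivities}

For $j\geq0$, define
\[
\lambda_j=2^{-j},\qquad D_j=\sigma'(2^j),\qquad\cB_j=\{\gamma+D_j|k|^2\leq\lambda_j\},\qquad\cA_j=\cB_j\setminus\cB_{j+1}.
\]
We also set $a_j=\mu(\cB_j)/\lambda_j$ and $V^j=V_{\cB_j}$.

\begin{lemma}\label{lem:scales}
We have $D_j\uparrow\infty$, $\sigma(t)/t=\sigma'(t)+O(1)$, and
\begin{equation}\label{eq:incr}
a_j\lesssim D_{j+1}-D_j\lesssim1 .
\end{equation}
On $\cA_j$ we have $\gamma+D_j|k|^2\asymp\lambda_j$. Moreover, for $l\geq m$ and $\theta\in\{\frac12,1\}$,
\begin{gather}
\frac{D_l}{D_m}\lesssim1+l-m,\qquad\sum_{j\geq m}\frac{a_j}{D_j^{1+\theta}}\lesssim D_m^{-\theta},\qquad\sum_{j=m}^{l-1}\frac{a_j}{D_j}\lesssim\log\frac{D_l}{D_m},\label{eq:sums}\\
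\|V-V^m\|_{-1}\lesssim D_m,\qquad\int_{\{\gamma\leq\lambda_m\}\setminus\cB_l}\frac{d\mu}{\gamma+|k|^2}\lesssim l-m+\log(2+D_l).\label{eq:bare}
\end{gather}
\end{lemma}

\begin{proof}
By convexity, $\sigma(t)\gtrsim t$ for $t\geq1$. Together with $\mu(\gamma+|k|^2\leq\lambda)\lesssim\lambda$, this gives $\sigma''(t)\lesssim1/t$. Hence $D_{j+1}-D_j\lesssim1$ and $t\sigma'(t)-\sigma(t)=\int_0^ts\sigma''(s)\,ds\lesssim t$. If $\sigma'\leq C$, then $\int_0^\infty\sigma''\geq\int(\gamma+C|k|^2)^{-1}d\mu=\infty$, a contradiction. So $D_j\to\infty$. For $t\in[2^j,2^{j+1}]$ the exponent in \eqref{eq:corrsin} is bounded on $\cB_j$, so $\sigma''(t)\gtrsim\mu(\cB_j)$. This proves \eqref{eq:incr}.

In particular $D_{j+1}\asymp D_j$, which gives the claim on $\cA_j$. The bounds \eqref{eq:sums} follow from \eqref{eq:incr} by comparing sums with integrals. Next, $\|V-V^m\|_{-1}^2\lesssim1+\sum_{j<m}D_ja_j\lesssim D_m^2$. Finally, $\gamma+|k|^2\gtrsim\lambda_l/D_l$ outside $\cB_l$, so the last bound follows from \eqref{eq:dyadic}.
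\end{proof}

The expansion in the next subsection is governed by the recursion
\begin{equation}\label{eq:rec}
\kappa_{j+1}=\kappa_j+c_j(\kappa_j),\qquad c_j(z)=\int_{\cA_j}\frac{d\mu}{\gamma+z|k|^2}.
\end{equation}
We show that it forgets its initial value and follows \eqref{eq:corrsin}.

\begin{lemma}\label{lem:rec}
Let $K^{-1}\leq\kappa_m/D_m\leq K$, and define $\kappa_j$ for $j>m$ by \eqref{eq:rec}. Then $\kappa_j/D_j\to1$. Furthermore, $\kappa_j\asymp D_j$ for $j\geq m$, with constants depending on $K$ but not on $m$.
\end{lemma}

\begin{proof}
We first show that $S_n=\sum_{j<n}c_j(D_j)$ is asymptotic to $D_n$. We have
\[
D_n=\kappa+\int\!\!\int_0^{2^n}e^{-\gamma s-|k|^2\sigma(s)}\,ds\,d\mu .
\]
The modes in $\cB_n$ and those outside $\cB_0$ contribute $O(1)$. On $\cA_j$, substitute $s=2^jr$. By Lemma \ref{lem:scales}, the ratio $\sigma(2^jr)/(2^jrD_j)$ tends to $1$ locally uniformly in $r>0$. It is bounded below for $r\geq1$. Hence, uniformly on $\cA_j$, the time integral over $[0,\infty)$ equals $(1+o(1))(\gamma+D_j|k|^2)^{-1}$ as $j\to\infty$. The integral over $[2^n,\infty)$ is $\lesssim2^j\exp(-c2^{n-j})$ for $j<n$, and these tails contribute $O(1)$ in total. Thus $S_n\sim D_n$.

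Suppose that $\kappa_n>D_n$. Let $l\geq m$ be minimal such that $\kappa_j>D_j$ for all $l\leq j\leq n$. As $c_j$ is non-increasing, $\kappa_n-\kappa_l\leq S_n-S_l$. If $l>m$, then \eqref{eq:bare} gives $\kappa_l-D_l\leq c_{l-1}(D_0/K)\lesssim\log(2+D_n)$. The case $\kappa_n<D_n$ is treated in the same way, using $D_l-D_{l-1}\lesssim1$. In both cases
\[
|\kappa_n-D_n|\leq|\kappa_m-D_m|+o(D_n),
\]
uniformly in $m$. Both claims follow, since $|\kappa_m-D_m|\leq K(\kappa_n\wedge D_n)$.
\end{proof}

\subsection{An Iterated Two-Scale Expansion}

Let $(\kappa_j)_{j\geq m}$ be as in Lemma \ref{lem:rec}. Constants in this subsection may depend on $K$. Fix $n\geq m$ and a wave vector $p$ with
\begin{equation}\label{eq:p}
D_n|p|^2\leq\lambda_n .
\end{equation}
Define
\[
\cL_j=-\G+\kappa_j\Delta+V^j\cdot\nabla,\qquad\phi_j=(\G-\kappa_j\Delta)^{-1}V_{\cA_j},
\]
and, going from large to small scales,
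\begin{equation}\label{eq:w}
w_n=e^{ip\cdot x},\qquad w_j=w_{j+1}+\phi_j\cdot\nabla w_{j+1},\qquad m\leq j<n .
\end{equation}
The associated energies are $E_j=\|\DD w_j\|^2+\kappa_j\|\nabla w_j\|^2$. Note that $E_n=\kappa_n|p|^2$.

\begin{proposition}\label{prop:ladder}
We have $\cL_mw_m=(ip\cdot V^n-\kappa_n|p|^2)e^{ip\cdot x}+r$, where
\begin{equation}\label{eq:ladder}
\|r\|_{-1}^2\lesssim D_m^{-1/2}D_n|p|^2,\qquad0\leq E_m-E_n\lesssim D_m^{-1}D_n|p|^2 .
\end{equation}
Moreover, $\|w_m-w_n\|_{L^6}\lesssim2^{n/2}|p|$ and $\|\nabla w_m\|_{L^6}\lesssim(1+n)^C|p|$ for a constant $C$.
\end{proposition}

\begin{proof}
The observable $w_j$ depends only on the shells $\cA_j,\dots,\cA_{n-1}$, and has degree at most one in each. Summing geometric series and using \eqref{eq:p}, we find that
\begin{equation}\label{eq:support}
g+D_j|q|^2\lesssim\lambda_j\qquad\text{on the support of }\nu_{w_j}.
\end{equation}
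Put $\psi_j=\phi_j\cdot\nabla w_{j+1}$. The kernels of $w_n$ and of the various $\psi_j$ have disjoint supports, so their spectral measures add. Write $c_j=c_j(\kappa_j)$ and $b_j=\int_{\cA_j}(\gamma+\kappa_j|k|^2)^{-2}d\mu\lesssim a_j/\lambda_j$. By (F1), $\|\psi_j\|^2=b_j\|\nabla w_{j+1}\|^2$.

\smallskip
\emph{Step 1: The energy.} Integrate $g+\kappa_j|q|^2$ against $\nu_{\psi_j}$ using (F1). The cross term $k\cdot q$ is odd in $k$ and drops out. The term $\gamma+\kappa_j|k|^2$ gives $c_j\|\nabla w_{j+1}\|^2$, which makes up exactly for the difference between $\kappa_j$ and $\kappa_{j+1}$. Therefore
\begin{equation}\label{eq:energy}
E_j-E_{j+1}=b_j\int|q|^2(g+\kappa_j|q|^2)\,d\nu_{w_{j+1}}\geq0 .
\end{equation}
Set $\tilde a_j=\sum_{i\geq j}2^{(j-i)/2}a_i+2^{j-n}D_j$. Exchanging the order of summation and using \eqref{eq:sums}, we get
\begin{equation}\label{eq:atilde}
\sum_{j=m}^{n-1}\tilde a_jD_j^{-1-\theta}\lesssim D_m^{-\theta},\qquad\theta\in\{\tfrac12,1\}.
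\end{equation}
For $i>j$ we have $\|\psi_i\|^2\lesssim a_iE_{j+1}/(\lambda_iD_j)$. By \eqref{eq:support} and \eqref{eq:p},
\begin{equation}\label{eq:Z}
Z_j:=\int(g+D_j|q|^2)^2\,d\nu_{w_{j+1}}\lesssim\sum_{j<i<n}\lambda_i^2\|\psi_i\|^2+\lambda_nE_n\lesssim\frac{\lambda_j\tilde a_jE_{j+1}}{D_j}.
\end{equation}
Thus $E_j-E_{j+1}\lesssim b_jZ_j/D_j\lesssim\tilde a_jD_j^{-2}E_{j+1}$. With \eqref{eq:atilde}, this proves the second bound in \eqref{eq:ladder}. In particular, $E_j\lesssim E_n$ for all $j$.

\smallskip
\emph{Step 2: The remainder.} Let $u=w_{j+1}$. We use (F1), the equation for $\phi_j$, the identity $\E[V^j\otimes\phi_j]=c_j\,\id$, and the fact that $\phi_j$ and $V^j$ are divergence-free. The product rule gives
\begin{gather*}
\cL_jw_j=\cL_{j+1}u+\nabla\cdot f_j,\\
f_j=-\phi_j\,(\G+\kappa_j\Delta)u+2\kappa_j(\nabla^2u)\phi_j+\big(V^j\otimes\phi_j-\E[V^j\otimes\phi_j]\big)\nabla u .
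\end{gather*}
Hence $r=\sum_{j=m}^{n-1}\nabla\cdot f_j$. Every kernel of $f_j$ involves a mode of $\cA_j$ and no mode outside $\cB_j$. So the summands are orthogonal for $\|\cdot\|_{-1}$. Also $|q|^2\lesssim\lambda_j/D_j$ on the support of $\nu_{f_j}$.

Applying (F2) shell by shell gives
\begin{equation}\label{eq:Vu}
\|V^{j+1}\otimes\nabla u\|\lesssim\sum_{i>j}(\lambda_ia_i)^{1/2}\|\nabla u\|\lesssim(\lambda_j\tilde a_j)^{1/2}\|\nabla u\| .
\end{equation}
The contribution of $V_{\cA_j}$ to $f_j$ has norm $\lesssim(\lambda_ja_j)^{1/2}\|\phi_j\|\|\nabla u\|$, by (F1) and (F2). Together with \eqref{eq:Z}, this yields
\begin{equation}\label{eq:f}
\|f_j\|^2\lesssim\lambda_j\|\phi_j\|^2\,\tilde a_jE_n/D_j .
\end{equation}

Split $\phi_j=\phi_j'+\phi_j''$, where $\phi_j'$ consists of the modes with $\gamma\geq\lambda_jD_j^{-1/2}$. Since $f_j$ is linear in $\phi_j$, we get $f_j=f_j'+f_j''$, and \eqref{eq:f} holds for each part.
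\begin{itemize}
\item On the support of $\nu_{f_j'}$ we have $g\geq\lambda_jD_j^{-1/2}$. So $\|\nabla\cdot f_j'\|_{-1}^2\lesssim D_j^{-1/2}\|f_j'\|^2$. Also $\lambda_j\|\phi_j'\|^2\lesssim1$.
\item The modes of $\phi_j''$ satisfy $\gamma+|k|^2\lesssim\lambda_jD_j^{-1/2}$. So $\lambda_j\|\phi_j''\|^2\lesssim D_j^{-1/2}$. Also $\|\nabla\cdot f_j''\|_{-1}\lesssim\|f_j''\|$. This is clear for $\kappa>0$. For $\kappa=0$, every mode of $\cA_j$ has $\gamma\gtrsim\lambda_j/D_j$, so that $g\gtrsim|q|^2$.
\end{itemize}
Consequently $\|\nabla\cdot f_j\|_{-1}^2\lesssim\tilde a_jD_j^{-3/2}E_n$, and \eqref{eq:atilde} gives the bound on $r$.

\smallskip
\emph{Step 3: Sixth moments.} The observables $\hat w_j=5^{\N/2}w_j$ satisfy \eqref{eq:w} with $\sqrt5\,\phi_j$ in place of $\phi_j$. By \eqref{eq:support},
\[
\|\nabla\hat w_j\|^2\leq(1+Ca_j/D_j)\|\nabla\hat w_{j+1}\|^2 .
\]
So \eqref{eq:sums} gives $\|\nabla\hat w_j\|^2\lesssim(1+n-j)^C|p|^2$. It follows that
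\[
\|\hat w_m-w_n\|^2\lesssim\sum_{j<n}2^j(1+n-j)^C|p|^2\lesssim2^n|p|^2,
\]
and we conclude with (F3).
\end{proof}

\begin{remark}\label{rem:affine}
For a unit vector $e$, we may also start \eqref{eq:w} from $w_n=e\cdot x$. This \emph{affine version} is the limit of $(w_j-1)/(i|p|)$ as $p\to0$ in the direction $e$, because $e^{-ip\cdot x}w_j$ is a polynomial in $p$. It is the sum of $e\cdot x$ and a centered stationary observable, and it satisfies $\cL_mw_m=e\cdot V^n+r$. By Fatou's lemma, all the estimates remain valid with $|p|$ replaced by $1$.
\end{remark}

\subsection{A Good Starting Scale}

The error in \eqref{eq:ladder} is small when $m$ is large. We must now relate $\cL$ to one of the operators $\cL_j$ with large $j$. For a given $m$, call the modes with $\gamma>\lambda_m$ \emph{fast} and the others \emph{slow}. Put $V^\ff=V_{\{\gamma>\lambda_m\}}$ and $\cL^\ff=-\G+\kappa\Delta+V^\ff\cdot\nabla$.

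\begin{proposition}\label{prop:start}
For every $\delta\in(0,1)$ there are arbitrarily large $m$ with the following property. There is a centered, stationary, $\R^d$-valued observable $\chi$ of the fast modes, of degree at most $2\lceil D_m^3\rceil$, such that
\begin{equation}\label{eq:start}
\|\cL^\ff\chi+V^\ff\|_{-1}+\|V_A\cdot\nabla\chi\|_{-1}\leq\delta\sqrt{D_m}
\end{equation}
for every set $A$ of slow modes, and
\begin{equation}\label{eq:start2}
\|\chi\|_1^2\lesssim D_m,\qquad\E[\chi\otimes V]=(\hat\kappa-\kappa)\,\id\quad\text{with}\quad\hat\kappa\asymp D_m .
\end{equation}
The constants in \eqref{eq:start2} do not depend on $\delta$ or $m$.
\end{proposition}

\begin{proof}
Let $h$ be a large integer and $L=2h^2$. Below, $o(1)$ refers to $h\to\infty$. We construct $\chi_e=e\cdot\chi$ for a unit vector $e$. The construction is linear in $e$ and commutes with orthogonal transformations. So the norms below do not depend on $e$, and $\E[\chi\otimes V]$ is a multiple of the identity.

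\smallskip
\emph{Step 1: Choice of the scale.} For $0\leq j\leq L$, let $\mathcal P_j$ be the space of real, centered, stationary observables of the modes $\{\gamma>\lambda_j\}$ with degree at most $2\lceil D_L^3\rceil$. The form $-\langle\cL u,v\rangle$ is bounded on $\mathcal P_L$. It is coercive there, since $\|u\|_1^2\geq\lambda_L\|u\|^2$. By the Lax--Milgram lemma, there is a unique $u\in\mathcal P_L$ with
\begin{equation}\label{eq:galerkin}
\langle\cL u+e\cdot V,v\rangle=0\qquad\forall\,v\in\mathcal P_L .
\end{equation}
Taking $v=u$ and using \eqref{eq:bare} gives $\|u\|_1\lesssim D_L\lesssim L$.

Let $u^j\in\mathcal P_j$ be the conditional expectation of $u$ given the modes $\{\gamma>\lambda_j\}$. Put $z_{-1}=u^0$ and $z_j=u^{j+1}-u^j$. These conditional expectations commute with $\G$ and $\nabla$, so
\[
\cE_j:=1+\|u^j\|_1^2=1+\sum_{i<j}\|z_i\|_1^2 .
\]
This sequence is non-decreasing, with values between $1$ and $CL^2$. Cut $[0,L]$ into $h$ intervals of length $2h$. One of them, with midpoint $m\geq h$, satisfies
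\[
\cE_{m+h}/\cE_{m-h}\leq(CL^2)^{1/h}=1+o(1).
\]
Thus $\|z_j\|_1^2=o(\cE_m)$ uniformly for $m-h\leq j<m+h$. For the other $j$ we use $\|z_j\|_1\lesssim L$. It follows that
\begin{equation}\label{eq:pigeon}
\sum_j2^{-\beta|j-m|/2}\|z_j\|_1=o\big(\sqrt{\cE_m}\big).
\end{equation}

\emph{Step 2: $u^m$ is almost a corrector.} Let $v\in\mathcal P_m$ and $Y_j=V_{\{\lambda_{j+1}<\gamma\leq\lambda_j\}}$. The difference $u-u^m$ is orthogonal to all observables of the fast modes. For $j\geq m$, the observable $Y_j\cdot\nabla v$ is orthogonal to every $z_i$ with $i\neq j$. So \eqref{eq:galerkin} gives
\[
\langle\cL^\ff u^m+e\cdot V^\ff,v\rangle=-\langle u-u^m,\cL^*v\rangle=\sum_{j=m}^{L-1}\langle z_j,Y_j\cdot\nabla v\rangle .
\]
By Lemma \ref{lem:adv}(b) and \eqref{eq:pigeon},
\begin{equation}\label{eq:almost}
|\langle\cL^\ff u^m+e\cdot V^\ff,v\rangle|\leq o\big(\sqrt{\cE_m}\big)\|v\|_1\qquad\forall\,v\in\mathcal P_m .
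\end{equation}
Taking $v=u^m$, we obtain
\begin{equation}\label{eq:khat}
\hat\kappa:=\kappa+\langle u^m,e\cdot V\rangle=(1+o(1))\cE_m+O(1).
\end{equation}

\emph{Step 3: Cutting off the degree.} Let $Q=\lceil D_m^3\rceil$. Let $\eta$ equal $1$ on $[0,Q]$, vanish on $[2Q,\infty)$, and be affine in between. Set $\chi_e=\eta(\N)u^m$. Then $\|\chi_e\|_1^2\leq\cE_m$, $\langle\chi_e,e\cdot V\rangle=\hat\kappa-\kappa$, and
\[
\cL^\ff\chi_e+e\cdot V^\ff=\eta(\N)\big(\cL^\ff u^m+e\cdot V^\ff\big)+\big[V^\ff\cdot\nabla,\eta(\N)\big]u^m .
\]
The first term on the right lies in $\mathcal P_m$. By \eqref{eq:almost}, its $\|\cdot\|_{-1}$ norm is $o(\sqrt{\cE_m})$. By Lemma \ref{lem:adv}(c) and \eqref{eq:bare}, the norm of the commutator is $\lesssim Q^{-1/2}D_m\sqrt{\cE_m}=o(\sqrt{\cE_m})$. Next, for a set $A$ of slow modes, apply Lemma \ref{lem:adv}(b) to each $\eta(\N)z_j$ with $j<m$, and use \eqref{eq:pigeon}. Altogether,
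\begin{equation}\label{eq:start3}
\|\cL^\ff\chi_e+e\cdot V^\ff\|_{-1}+\|V_A\cdot\nabla\chi_e\|_{-1}=o\big(\sqrt{\cE_m}\big),
\end{equation}
uniformly in $A$.

\smallskip
\emph{Step 4: Comparison of $\cE_m$ and $D_m$.} Apply Remark \ref{rem:affine} to the field $-V$, with the shells $\cA_0,\dots,\cA_{m-1}$ and $\kappa_0=D_0$. Write the result as $w_0=e\cdot x+\Phi$. Then
\[
\cL^*w_0=-e\cdot V^m+r^*,\qquad r^*=r+(\kappa-\kappa_0)\Delta\Phi-(V-V^0)\cdot\nabla w_0 .
\]
By \eqref{eq:ladder}, we have $\|r\|_{-1}+\|\Phi\|_1+\|\nabla w_0\|\lesssim\sqrt{D_m}$. As in Step 2 of the preceding proof, $|q|^2\lesssim g+\kappa|q|^2$ on the support of $\nu_\Phi$. Hence $\|\Delta\Phi\|_{-1}\lesssim\|\nabla\Phi\|$. Lemma \ref{lem:adv}(a) bounds the last term, and so $\|r^*\|_{-1}\lesssim\sqrt{D_m}$.

Pair the equation with $\chi_e$, which is independent of $V^m$. This gives
\[
\langle\cL\chi_e,\Phi\rangle-(\hat\kappa-\kappa)=O\big(\sqrt{D_m\cE_m}\big).
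\]
By \eqref{eq:start3}, we may replace $\cL\chi_e$ by $-e\cdot V^\ff$ at the cost of an error of the same order. The first chaos component of $\Phi$ is $-\sum_{j<m}(\G-\kappa_j\Delta)^{-1}e\cdot V_{\cA_j}$. Thus, by \eqref{eq:rec} and \eqref{eq:bare},
\[
-\langle e\cdot V^\ff,\Phi\rangle=\sum_{j<m}\int_{\cA_j\cap\{\gamma>\lambda_m\}}\frac{d\mu}{\gamma+\kappa_j|k|^2}=\kappa_m+O(\log D_m).
\]
Since $\kappa_m\sim D_m$ by Lemma \ref{lem:rec}, we conclude from \eqref{eq:khat} that
\[
\big|(1+o(1))D_m-(1+o(1))\cE_m\big|\lesssim\sqrt{D_m\cE_m}.
\]
This forces $\cE_m\asymp D_m$. The proposition now follows from \eqref{eq:khat} and \eqref{eq:start3} by taking $h$ large.
\end{proof}

\subsection{Approximate Eigenfunctions}

We now join the two constructions. A logarithmic number of shells is left out between them.

\begin{proposition}\label{prop:eigen}
For every $\delta\in(0,1)$ and all $n\geq n_0(\delta)$, there is a number $\kappa_n$ with $|\kappa_n/D_n-1|\leq\delta$ such that the following holds. For every $p$ satisfying \eqref{eq:p}, there is an observable $w$ with
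\begin{gather}
\cL w=(ip\cdot V^n-\kappa_n|p|^2)e^{ip\cdot x}+r,\qquad\|r\|_{-1}\lesssim\delta\sqrt{D_n}\,|p|,\label{eq:eigen}\\
\|w-e^{ip\cdot x}\|_{L^6}\lesssim2^{n/2}|p|,\qquad\|\DD w\|^2+\kappa\|\nabla w\|^2=(1+O(\delta))D_n|p|^2 .\label{eq:eigen2}
\end{gather}
The constants do not depend on $\delta$, $n$, or $p$. The same estimates hold for the affine version, with $\cL w=e\cdot V^n+r$, with $e\cdot x$ in place of $e^{ip\cdot x}$, and with $1$ in place of $|p|$.
\end{proposition}

\begin{proof}
Take $m$, $\chi$, $\hat\kappa$ from Proposition \ref{prop:start}, with $D_m\geq2\delta^{-4}$. Set $l=m+\lceil6\log_2D_m\rceil$, so that $D_l\asymp D_m$ by \eqref{eq:incr}. Start the recursion \eqref{eq:rec} at $\kappa_l=\hat\kappa$. By \eqref{eq:start2}, Lemma \ref{lem:rec} and Proposition \ref{prop:ladder} apply with $l$ in place of $m$, and with a constant $K$ independent of $\delta$. Let $u=w_l$ and
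\begin{equation}\label{eq:final}
w=u+\chi\cdot\nabla u .
\end{equation}
By \eqref{eq:ladder}, $\|\nabla u\|^2\lesssim D_n|p|^2/D_m$.

Write $V=V^\ff+U+V^l$ and $Y=V^\ff+U$. By \eqref{eq:bare}, $\|U\|_{-1}^2\lesssim\log D_m$ and $\|Y\|_{-1}\lesssim D_m$. Summing over repeated indices, we have $\cL w-\cL_lu=T_1+\dots+T_5$, where
\begin{align*}
T_1&=U\cdot\nabla u,&T_2&=(\cL^\ff\chi_a+V_a^\ff+U\cdot\nabla\chi_a)\,\partial_au,\\
T_3&=\partial_b\chi_a\,(V_b^l\partial_au+2\kappa\partial_{ab}u),&T_4&=\chi_a\,(-\G+\kappa\Delta+V^l\cdot\nabla)\partial_au,\\
T_5&=(\chi_aY_b-\E[\chi_aY_b])\,\partial_{ab}u .
\end{align*}
Lemma \ref{lem:adv}(a) gives $\|T_1\|_{-1}\lesssim\sqrt{\log D_m}\,\|\nabla u\|$.

The other terms are sums of products $fv$ of the following kind. The factor $f$ depends on modes outside $\cB_l$, and $g\geq\lambda_m$ on the support of $\nu_f$. The factor $v$ depends on modes in $\cB_l$, and $|q|^2\lesssim\lambda_m$ on the support of $\nu_v$. By (F1), such a product satisfies $\|fv\|_{-1}\lesssim\|f\|_{-1}\|v\|$. In particular, \eqref{eq:start} gives $\|T_2\|_{-1}\lesssim\delta\sqrt{D_m}\,\|\nabla u\|$.

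For the first factors in $T_3$, $T_4$, and $T_5$, we have
\[
\|\nabla\chi\|_{-1}\lesssim\lambda_m^{-1/2}D_m^{1/2},\qquad\|\chi\|_{-1}\lesssim\lambda_m^{-1}D_m^{1/2},\qquad\|\chi_aY_b-\E[\chi_aY_b]\|_{-1}\lesssim\lambda_m^{-1/2}D_m^3 .
\]
The first bound is Lemma \ref{lem:adv}(b), and the second follows from $g\geq\lambda_m$. The third is Lemma \ref{lem:adv}(d). Indeed, it suffices to test against observables $v$ of degree $O(D_m^3)$ with $g\geq\lambda_m$ on their spectrum, and these satisfy $\|v\|\leq\lambda_m^{-1/2}\|v\|_1$.

For the second factors, use \eqref{eq:support} and apply (F2) shell by shell as in \eqref{eq:Vu}. Their norms are $\lesssim\lambda_l^{1/2}\|\nabla u\|$ in $T_3$ and $T_5$, and $\lesssim\lambda_l\|\nabla u\|$ in $T_4$. As $\lambda_l/\lambda_m\leq D_m^{-6}$, we get $\|T_3+T_4+T_5\|_{-1}\lesssim\|\nabla u\|$. Hence
\[
\|\cL w-\cL_lu\|_{-1}\lesssim\big(\sqrt{\log D_m}+\delta\sqrt{D_m}\big)\|\nabla u\|\lesssim\delta\sqrt{D_n}\,|p| .
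\]
Together with \eqref{eq:ladder}, this proves \eqref{eq:eigen}.

The $L^6$ bound follows from Proposition \ref{prop:ladder} once $n$ is so large that $\|\chi\|_{L^6}(1+n)^C\leq2^{n/2}$. Finally, $\langle e^{ip\cdot x},w\rangle=1$, and $w$ does not depend on the modes in $\cB_n$. Therefore
\[
\|w\|_1^2=-\mathrm{Re}\langle\cL w,w\rangle=\kappa_n|p|^2+O(\|r\|_{-1}\|w\|_1),
\]
which gives the last bound in \eqref{eq:eigen2}. The affine version follows as in Remark \ref{rem:affine}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

As in \cite{GLS}, we use the following result of Aldous \cite[Proposition 1.2]{Ald}.

\begin{proposition}\label{prop:aldous}
Let $M^k$ be continuous martingales whose finite-dimensional distributions converge to those of a continuous martingale $M$. If $(M_t^k)_k$ is uniformly integrable for each $t$, then $M^k\Rightarrow M$ in $\mathcal C([0,T],\R)$.
\end{proposition}

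\begin{proof}[Proof of Theorem \ref{thm:A}]
Lemma \ref{lem:scales} shows that $\sigma(t)/t\to\infty$. It also shows that $\eps R_\eps^2\sim2D_n$ whenever $2^n\asymp1/\eps$. We apply Proposition \ref{prop:eigen} with such $n$, and with $\delta=\delta(\eps)$ tending to zero so slowly that $n\geq n_0(\delta)$.

\smallskip
\emph{Finite-dimensional distributions.} Fix $\zeta\in\R^d$ and put $p=\zeta/R_\eps$. Take the largest $n$ with $2^n\eps(1+|\zeta|^2)\leq1$. Then \eqref{eq:p} holds for small $\eps$, and $\kappa_n|p|^2/\eps\to|\zeta|^2/2$. Apply Proposition \ref{prop:ito}(b) to $w$. On $[0,T/\eps]$, the integral of $r$ is $O(\delta)$ in $L^2$ by Proposition \ref{prop:ito}(c). By Proposition \ref{prop:ito}(a) and $\|V^n\|\lesssim2^{-n/2}$, the contributions of $p\cdot V^n$ and of $w-e^{ip\cdot x}$ are $O(D_n^{-1/2})$. Hence
\[
e^{i\zeta\cdot X_t^\eps}+\frac{|\zeta|^2}2\int_0^te^{i\zeta\cdot X_s^\eps}\,ds
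\]
differs from a martingale by $o(1)$ in $L^2$, uniformly in $t\leq T$. Let $s\leq t$, and let $F$ be a function of $(X_v^\eps)_{v\leq s}$ with $|F|\leq1$. Gr\"onwall's lemma gives
\[
\E\big[Fe^{i\zeta\cdot(X_t^\eps-X_s^\eps)}\big]=e^{-|\zeta|^2(t-s)/2}\,\E[F]+o(1),
\]
uniformly in $F$. By induction on the number of times, the finite-dimensional distributions converge to those of $W$.

\smallskip
\emph{Mean square displacement.} Let $2^n\leq1/\eps<2^{n+1}$, and let $w=e\cdot x+\Phi$ be the affine version in Proposition \ref{prop:eigen}. With the martingale $M$ of Proposition \ref{prop:ito}(b),
\begin{equation}\label{eq:decomp}
e\cdot X_t=M_t+\int_0^t(r+e\cdot V^n)(s,X_s)\,ds-\Phi(t,X_t)+\Phi(0,0).
\end{equation}
The supremum of the integral over $t\leq T/\eps$ is $o(R_\eps)$ in $L^2$. Also $\|\Phi\|_{L^6}\lesssim\eps^{-1/2}=o(R_\eps)$. By \eqref{eq:eigen2}, $\E M_t^2=(2+o(1))D_nt$. Thus $\E(e\cdot X_{1/\eps})^2\sim R_\eps^2$, which is the first assertion.

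\smallskip
\emph{Tightness.} The martingales $R_\eps^{-1}M_{\cdot/\eps}$ are bounded in $L^2$. By \eqref{eq:decomp}, their finite-dimensional distributions converge to those of a Wiener process. So they converge weakly, by Proposition \ref{prop:aldous}.

To transfer this to $X$, we need a crude maximal bound. Let $1\leq\tau\leq1/\eps$ and $2^j\leq\tau<2^{j+1}$. Apply Proposition \ref{prop:ito}(c) to $V-V^j$, and use \eqref{eq:bare} and $\|V^j\|_{L^6}\lesssim\tau^{-1/2}$. This gives
\[
\Big\|\sup_{t\leq\tau}|X_t|\Big\|_{L^6}\lesssim D_n\sqrt\tau .
\]
Take a grid of mesh $\tau=\eps^{-1}D_n^{-2}$ in $[0,T/\eps]$. It has $O(D_n^2)$ points. By Proposition \ref{prop:ito}(a), $X$ has stationary increments. Hence the maximum of $|\Phi(t,X_t)|$ over the grid and the maximal oscillation of $X$ between grid points are both
\[
O\big(D_n^{1/3}\eps^{-1/2}\big)=o(R_\eps)\qquad\text{in }L^6 .
\]
Since the rescaled martingales are tight and $\eps\tau\to0$, it follows that
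\begin{equation}\label{eq:unif}
R_\eps^{-1}\sup_{t\leq T/\eps}|e\cdot X_t-M_t|\to0\qquad\text{in probability}.
\end{equation}
So every component of $X^\eps$ is tight, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Write $D=\sigma'$, so that $\sigma(t)\sim tD(t)$. If $\mathfrak m(|k|^2\leq\rho)\sim\alpha\rho^\theta$, integration by parts gives $\int e^{-v|k|^2}d\mathfrak m\sim\alpha\Gamma(1+\theta)v^{-\theta}$ as $v\to\infty$. Hence \eqref{eq:corrsin} gives $tD'\sim\alpha/D$ in the first case, and $tD'\sim\alpha\Gamma(2-\beta)D^{\beta-1}$ in the second. In the third case, $\sigma(t)\lesssim t\log t$, so $|k|^2\sigma(t)\to0$ uniformly on the modes with $\gamma t$ bounded. This gives $tD'\sim\alpha$. Integrating these relations proves the claim.
\end{proof}

\section{Homogenization}\label{sec:hom}

\subsection{Statement of the Result}

Fix distinct points $x_1,\dots,x_N\in\R^d$. Let $X^1,\dots,X^N$ solve the equation in \eqref{eq:sde} with the same field $V$, with independent Wiener processes, and with $X_0^a=R_\eps x_a$.

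\begin{theorem}\label{thm:B}
Assume Condition \ref{cond}, and suppose that the bound in (i) holds for all $\lambda,\rho>0$.
\begin{enumerate}
\item The $N$-point motion $(R_\eps^{-1}X^a_{\cdot/\eps})_{a\leq N}$ converges weakly in $\mathcal C([0,T],\R^{Nd})$ to $(x_a+W^a)_{a\leq N}$, where the $W^a$ are independent standard Wiener processes.
\item Let $\vartheta_0$ be bounded and continuous. Let $\vartheta^\eps$ be the solution, given by the characteristics, of
\[
\partial_t\vartheta^\eps+\frac1{\eps R_\eps}V\Big(\frac t\eps,R_\eps x\Big)\cdot\nabla\vartheta^\eps=\frac\kappa{\eps R_\eps^2}\Delta\vartheta^\eps,\qquad\vartheta^\eps(0,\cdot)=\vartheta_0 .
\]
Then, for every $t>0$ and $\psi\in L^1(\R^d)$,
\[
\int\vartheta^\eps(t,x)\psi(x)\,dx\to\int(e^{t\Delta/2}\vartheta_0)(x)\psi(x)\,dx\qquad\text{in mean square}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem covers the first two cases of Example \ref{ex}. The molecular coefficient $\kappa/(\eps R_\eps^2)$ tends to zero, so the limiting diffusion comes entirely from the transport term. In contrast with the Kunita flow of \cite{GLS}, the limiting particles share no common noise.
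\end{remark}

\subsection{Decorrelation of Distant Particles}

Fix $\delta\in(0,1)$, unit vectors $e,e'$, and $2^n\leq1/\eps<2^{n+1}$. Let $w,w'$ be the corresponding affine versions in Proposition \ref{prop:eigen}. Let $M,M'$ be their martingales along $X^a$ and $X^b$, where $a\neq b$. Since the two molecular noises are independent, the argument for Proposition \ref{prop:ito}(b) gives
\[
\langle M,M'\rangle_t=2\int_0^t\Upsilon_s\,ds,\qquad\Upsilon_s=\big\langle\DD w(s,X_s^a),\DD w'(s,X_s^b)\big\rangle_{\mathcal H}.
\]

\begin{lemma}\label{lem:cross}
Under the assumptions of Theorem \ref{thm:B},
\[
\limsup_{\eps\to0}\,\sup_{s\geq0}\,D_n^{-1}\,\E\big[|\Upsilon_s|\,\mathbf 1_{\{|X_s^a-X_s^b|\geq\delta R_\eps\}}\big]\lesssim\delta .
\]
\end{lemma}

\begin{proof}
We use the notation from the proof of Proposition \ref{prop:eigen}. By \eqref{eq:w} and \eqref{eq:final},
\[
\DD w=\DD\chi\cdot\nabla w_l+\sum_{j=l}^{n-1}\DD\phi_j\cdot\nabla w_{j+1}+\Big(\chi\cdot\DD\nabla w_l+\sum_{j=l}^{n-1}\phi_j\cdot\DD\nabla w_{j+1}\Big).
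\]
The terms in the bracket are orthogonal. By \eqref{eq:support}, the first has squared norm $\lesssim2^{m-l}D_n$. By \eqref{eq:energy}, the $j$th term of the sum has squared norm at most $E_j-E_{j+1}$. So the bracket has norm $\lesssim\delta\sqrt{D_n}$.

With an error of the same size, we may replace each component of $\DD\chi$ by a finite sum $\sum_iF_ih_i$. Here the $F_i$ are stationary observables of the fast modes, and the $h_i\in\mathcal H$ are supported on the fast modes. These sums do not depend on $n$. We treat $w'$ in the same way. By the Cauchy--Schwarz inequality and Proposition \ref{prop:ito}(a), applied to each particle separately, all these errors contribute $O(\delta D_n)$ to $\E|\Upsilon_s|$.

The remaining terms take values in mutually orthogonal subspaces of $\mathcal H$, one for the fast modes and one for each shell. By Cauchy--Schwarz again, it suffices to prove that
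\begin{equation}\label{eq:todo}
\lim_{|x|\to\infty}\langle e^{ik\cdot x}h_i,h_{i'}\rangle_{\mathcal H}=0,\qquad\lim_{\eps\to0}\sum_{j=l}^{n-1}D_j^{-1}\sup_{|x|\geq\delta R_\eps}|C_j(x)|=0,
\end{equation}
where
\[
C_j(x)=\int_{\cA_j}e^{ik\cdot x}\,\Pi(k)\,\frac{\gamma\,d\mu}{(\gamma+\kappa_j|k|^2)^2}.
\]

Since $d\geq2$, the Fourier transform of a smooth density on the unit sphere is $O(|x|^{-1/2})$. The first limit follows from the rotation invariance of $\mu$, by approximating $h_i\cdot\bar h_{i'}$ in $L^1(\mu)$ with smooth functions. For the second, let $\theta=(1-\beta)/4$. The strengthened form of Condition \ref{cond}(i) and a dyadic decomposition in $|k|$ give
\[
|C_j(x)|\lesssim\lambda_j^{-1}\int_{\cA_j}(|k||x|)^{-2\theta}\,d\mu\lesssim(\lambda_j|x|^2)^{-\theta}.
\]
As $R_\eps^2\asymp2^nD_n$, the sum in \eqref{eq:todo} is $\lesssim(\delta^2D_n)^{-\theta}$, which tends to zero.
\end{proof}

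\subsection{Proof of Theorem \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\delta(\eps)$ tend to zero so slowly that the expression in Lemma \ref{lem:cross} tends to zero as well. By Theorem \ref{thm:A}, the $N$-point motion is tight. By \eqref{eq:unif}, it is uniformly close in probability to a continuous martingale which is bounded in $L^2$. If such martingales converge weakly, they do so jointly with their brackets, and the limit is a martingale \cite[Theorem 2.2]{KP}.

Let $(Z^a)_{a\leq N}$ be a limit point. Each $Z^a$ is a Wiener process started at $x_a$. By Lemma \ref{lem:cross}, the bracket of $Z^a$ and $Z^b$ vanishes up to their first meeting time. Until then, $Z^a-Z^b$ is $\sqrt2$ times a Wiener process started away from the origin. Since $d\geq2$, it never reaches the origin. So all cross brackets vanish, and L\'evy's characterization proves the first claim.

For the second claim, $\vartheta^\eps(t,x)$ is the average over the molecular noise of $\vartheta_0$ at the end of the backward characteristic from $(t,x)$. These characteristics are driven by the field $-V(t/\eps-\cdot,\cdot)$, which has the law of $V$. Put $\bar\vartheta=e^{t\Delta/2}\vartheta_0$. The cases $N=1$ and $N=2$ of the first claim give
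\[
\E[\vartheta^\eps(t,x)]\to\bar\vartheta(x),\qquad\E[\vartheta^\eps(t,x)\vartheta^\eps(t,x')]\to\bar\vartheta(x)\bar\vartheta(x'),\qquad x\neq x' .
\]
Since $|\vartheta^\eps|\leq\sup|\vartheta_0|$, dominated convergence completes the proof.
\end{proof}

{\small
\begin{thebibliography}{CMOW22}
\bibitem[ABK24]{ABK} S.~Armstrong, A.~Bou-Rabee, and T.~Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115, 2024.
\bibitem[Ald89]{Ald} D.~Aldous. Stopping times and tightness. II. \emph{Ann. Probab.}, 17, 1989.
\bibitem[Cho18]{Cho} T.~Chojecki. Passive tracer in non-Markovian, Gaussian velocity field. arXiv:1802.03215, 2018.
\bibitem[CHT22]{CHT} G.~Cannizzaro, L.~Haunschmid-Sibitz, and F.~Toninelli. $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF. \emph{Ann. Probab.}, 50, 2022.
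\bibitem[CMOW22]{CMOW} G.~Chatzigeorgiou, P.~Morfe, F.~Otto, and L.~Wang. The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. arXiv:2212.14244, 2022.
\bibitem[CMT25]{CMT} G.~Cannizzaro, Q.~Moulard, and F.~Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344, 2025.
\bibitem[Cor59]{Cor} S.~Corrsin. Progress report on some turbulent diffusion research. \emph{Adv. Geophys.}, 6, 1959.
\bibitem[FK99]{FK} A.~Fannjiang and T.~Komorowski. Turbulent diffusion in Markovian flows. \emph{Ann. Appl. Probab.}, 9, 1999.
\bibitem[FW22]{FW} G.~de~Lima Feltes and H.~Weber. Brownian particle in the curl of 2-d stochastic heat equations. arXiv:2211.02194, 2022.
\bibitem[GLS22]{GLS} J.~Gehringer, X.-M.~Li, and J.~Sieber. Functional limit theorems for Volterra processes and applications to homogenization. \emph{Nonlinearity}, 35, 2022.
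\bibitem[Jan97]{Jan} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem[KLO12]{KLO} T.~Komorowski, C.~Landim, and S.~Olla. \emph{Fluctuations in Markov Processes}. Springer, 2012.
\bibitem[KO03]{KO} T.~Komorowski and S.~Olla. On the sector condition and homogenization of diffusions with a Gaussian drift. \emph{J. Funct. Anal.}, 197, 2003.
\bibitem[KP91]{KP} T.~G.~Kurtz and P.~Protter. Weak limit theorems for stochastic integrals and stochastic differential equations. \emph{Ann. Probab.}, 19, 1991.
\bibitem[LZ88]{LZ} T.~J.~Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque}, 157--158, 1988.
\bibitem[PS76]{PS} S.~C.~Port and C.~J.~Stone. Random measures and their application to motion in an incompressible fluid. \emph{J. Appl. Probab.}, 13, 1976.
\bibitem[Saf63]{Saf} P.~G.~Saffman. An approximate calculation of the Lagrangian auto-correlation coefficient for stationary homogeneous turbulence. \emph{Appl. Sci. Res. A}, 11, 1963.
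\bibitem[SVY00]{SVY} S.~Sethuraman, S.~R.~S.~Varadhan, and H.-T.~Yau. Diffusive limit of a tagged particle in asymmetric simple exclusion processes. \emph{Comm. Pure Appl. Math.}, 53, 2000.
\bibitem[TV12]{TV} B.~T\'oth and B.~Valk\'o. Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. \emph{J. Stat. Phys.}, 147, 2012.
\bibitem[WAG71]{WAG} T.~E.~Wainwright, B.~J.~Alder, and D.~M.~Gass. Decay of time correlations in two dimensions. \emph{Phys. Rev. A}, 4, 1971.
\end{thebibliography}
}
\end{document}
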